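\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wl}{\omega_{\log}}

\begin{document}

\title[A Uniform Bound for Gopakumar--Vafa Invariants]
{A Uniform Bound for Genus Zero Gopakumar--Vafa Invariants
of Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the absolute values of the genus zero Gopakumar--Vafa
invariants of degree $d$ of a polarized Calabi--Yau threefold $(X,H)$
add up to at most $C^dH^3$, where $C$ is an absolute constant.
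Hence the instanton expansions of all Calabi--Yau threefolds have
a common radius of convergence.
This follows from a bound for the genus zero Gromov--Witten invariants
of projective manifolds whose constant depends only on the dimension.
The proof raises the order of contact of a rational curve with $X$
step by step, and controls the steps by transfinite diameters
and the Weil--Petersson metric.
\end{abstract}

\maketitle

\section{Introduction}

By a Calabi--Yau (CY) threefold we mean a smooth connected complex
projective threefold with trivial canonical bundle.
The quintic in $\PP^4$ is the simplest example.
Hypersurfaces in other toric fourfolds have Picard numbers
up to several hundred.

Gopakumar and Vafa \cite{gv} predicted that the Gromov--Witten (GW)
invariants of a CY threefold are expressed by integers $n^g_\beta$,
the GV invariants, which count BPS states.
Their integrality and their vanishing in high genus were proved by
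Peng \cite{peng} and Konishi \cite{konishi} in the toric case,
and by Ionel--Parker \cite{ip} and Doan--Ionel--Walpuski \cite{diw}
in the compact case.

These theorems concern formal series.
To obtain a function on the K\"ahler moduli space, one must also know
how fast the invariants grow with $\beta$.
It is conjectured that, for a fixed manifold, the growth is at most
exponential \cite{z1,z2}.
Convergence has been established for toric varieties, flag varieties,
complete intersections and other targets accessible through torus actions
\cite{ir1,ci,z1,llyz,mi,ir2}.
For a general projective manifold, McLean \cite{mc} obtained a bound
in genus zero which is factorial in a multiple of the degree.
In physics one needs more than convergence.
Instanton sums are truncated on threefolds of very large Picard number,
at points where curves have only moderate area, and one has to exclude
that the invariants grow rapidly in some unexplored direction \cite{dk}.
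This raises the question whether the rate of growth can be bounded
independently of the threefold.

We answer this question affirmatively in genus zero.
There is an absolute constant $C$ such that
\[
\sum_{H\cdot\beta=d}|n^0_\beta(X)|\leq C^d\,H^3\qquad(d\geq1)
\]
for every CY threefold $X$ and every ample line bundle $H$.
The inequality is a consequence of theorem \ref{main},
which holds in any dimension. In particular, that theorem gives the
convergence of the big quantum cohomology of every projective manifold.
We do not treat higher genera, and we do not compute $C$.

As in \cite{mc}, we use Siebert's formula to reduce the problem to
the Segre class of the space of curves in $X$ inside a space of curves
in a projective space.
B\'ezout's theorem, applied to the equations of $X$, would introduce
a constant depending on $X$ at each of about $d$ steps.
Instead we put one point of the curve on $X$, which costs the degree of $X$
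once, and then raise the order of contact at this point.
This procedure is borrowed from Gathmann \cite{ga}, and we run it in the
manner of the St\"uckrad--Vogel algorithm \cite{sv}.
The main difficulty is that the curve may break at every step.
We attach to each point of contact a linear system of Vandermonde
determinants, and show that it is passed on to the new points of contact
with an error whose total is linear in $d$.

The paper is arranged as follows.
Section \ref{families} introduces families of rational curves and their volumes.
The main results are stated in section \ref{results}
and applied to CY threefolds in section \ref{cy}.
Sections \ref{PA} and \ref{PB} contain the proofs of the two main propositions.
Three lemmas are proved in the appendices.

\section{Families of Rational Curves}\label{families}

\subsection{Notations}
Let $X$ be a smooth connected complex projective variety of dimension
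$n\geq1$. The letter $C$ denotes positive constants which
{\em depend only on $n$}.
Chow groups have rational coefficients. We use the same symbol for
a line bundle and its first Chern class.

Except in theorem \ref{main} and section \ref{cy}, we assume that
\begin{equation}\label{hyp}
\begin{gathered}
\text{$H$ is very ample, $H-K_X$ is nef, and}\\
\text{the image of $X$ under $|H|$ is cut out by quadrics.}
\end{gathered}
\end{equation}
We set
\[
r=4n+7,\qquad c=n+3.
\]

Two standard facts will be used repeatedly.
First, an intersection number of nef divisors on a projective variety
does not decrease if each divisor is replaced by a nef divisor
which exceeds it by an effective one.
Second, the top Chern class of a globally generated bundle is the sum of
an effective cycle and of those components of the zero locus of a given
section which have the expected codimension \cite[\S12.2]{fulton}.

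\subsection{Embedding}
We embed $X$ in $\PP^r$ by $r+1$ very general sections of $H$,
which need not be linearly independent.
Let $N$ be the normal bundle.
The bundle $N(-1)$ is globally generated, with determinant $K_X+(n+1)H$.
Taking its exterior power of degree $r-n-1$, we find that
\begin{equation}\label{Hprime}
H':=K_X+(n+2)H\quad\text{and}\quad N^\vee\otimes H'
\quad\text{are globally generated.}
\end{equation}
The classes $cH-H'$ and $(r+2)H-\det N$ are nef.

Let $Y$ be the blow-up of $\PP^r$ along $X$, with exceptional divisor $E$.
The hyperplane class on $\PP^r$ and on $Y$ is also denoted by $H$.

\begin{lemma}\label{contact}
The divisor $cH-E$ has nonnegative degree on every rational curve in $Y$.
\end{lemma}

The proof is given in appendix \ref{appA}.
The statement persists over any algebraically closed extension
of $\mathbb{C}$, since it asserts that certain schemes of finite type are empty.

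\subsection{Marked Stable Maps}
Fix $d,l\geq1$. We set
\[
M=\Mbar_{0,l}(X,d)\ \subset\ A=\ev_1^{-1}(X)\ \subset\ \Mbar_{0,l}(\PP^r,d).
\]
Here $M$ is the union over all classes $\beta$ with $H\cdot\beta=d$.
The stack $A$ is smooth.

Consider the hyperplanes
\[
x_a=\lambda x_b\qquad(0\leq a<b\leq r,\quad\lambda=1,2,\ldots,9cr+2).
\]
Let $q$ be their number, and put $k=l+qd$.
A general curve in $A$ meets each of them in $d$ points,
which we add to the marked points in all possible orders.
Let $Z_0\subset\Mbar_{0,k}(\PP^r,d)$ be the closure of the resulting locus.
The forgetful map $\rho:Z_0\to A$ has degree $d!^q$.
Let $M_0=Z_0\times_AM$, and let $I$ be its ideal sheaf.

We regard the dual tree of a curve in $Z_0$ as rooted at the first
marked point $p_1$.
A {\em special point} of a component $v$ is a marked point or
a branch of a node on $v$.
Thus $v$ has one incoming special point $p_v$, and the others are outgoing.
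Let $m_v$ be the number of outgoing special points
and $d_v$ the degree of $v$.

\begin{lemma}\label{many}
For every curve in $Z_0$ and every component $v$, we have $m_v>9c\,d_v$.
\end{lemma}

\begin{proof}
We may assume $d_v>0$.
Some ratio $x_a/x_b$ has degree at least $d_v/r$ on $v$.
By the Riemann--Hurwitz formula, it takes the values $1,\ldots,9cr+2$
at no fewer than $9c\,d_v+2$ distinct points.
If such a point is not a node, then it is a limit of zeros of
$x_a-\lambda x_b$ on nearby smooth curves, so it is marked.
\end{proof}

In particular, the domains are stable curves and $Z_0$ is a projective scheme.

\begin{definition}
A {\em family} is an integral projective variety $Z$ with a morphism to $Z_0$.
Its components and special points are those of its generic curve.
\end{definition}

The closure of a component $v$ is a family of stable curves over $Z$,
marked by the special points of $v$.
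A special point $z$ gives two globally generated line bundles on $Z$:
the cotangent line $\psi_z$ and $L_z=\ev_z^*H$.

\subsection{Volume}
Let $\pi$ be the universal curve over $Z_0$, $f$ the universal map,
$L=f^*H$ and $\wl=\omega_\pi(p_1+\cdots+p_k)$. We set
\[
\Theta_0=\pi_*(\wl^2)+\pi_*(\wl\cdot L).
\]
This class is nef, because $\wl$ and $L$ are nef.
On a family, each of the two terms is a sum of nef classes,
one for each component.

A rational divisor class $\Theta$ on a family $Z$ is {\em admissible}
if $\Theta-\Theta_0$ is nef. We define
\[
\vol(Z,\Theta)=\int_Ze^{\Theta}=\frac{\Theta^{\dim Z}}{(\dim Z)!},
\qquad \vol(Z)=\vol(Z,\Theta_0),
\]
and extend the definition linearly to cycles,
which need not be of pure dimension.

\begin{lemma}\label{small}
Let $z$ be a special point of a family $Z$ and let $\Theta$ be admissible. Then
\begin{gather}
\vol(Z,\Theta+t\psi_z)\leq e^{C\sqrt{t}}\vol(Z,\Theta)\qquad(t\geq0),
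\label{sqrt}\\
\int_Z\psi_z\,e^\Theta\leq C\vol(Z,\Theta),\qquad
\int_ZL_z\,e^\Theta\leq r\vol(Z,\Theta).\label{cut}
\end{gather}
\end{lemma}

\begin{lemma}\label{initial}
$\vol(Z_0)\leq C^k\,l!\,d!^q\,H^n$.
\end{lemma}

These lemmas are proved in appendices \ref{appB} and \ref{appC}.
The inequalities (\ref{cut}) can be iterated,
because the components of a divisor on a family are again families.

\subsection{Chern Classes}
Suppose that a family $Z$ maps into $M_0$.
We call the line bundles $\ev_z^*\det N$ and
$\ev_z^*(\det N)^{2}\otimes\psi_z$ {\em elementary}.

\begin{lemma}\label{chern}
Let $P$ be a globally generated bundle of rank $m$ on such a family.
Assume that $P$ has a generically injective map to a direct sum of
elementary line bundles. Then $c(P)\cap[Z]$ is effective and
\[
\vol\big(c(P)\cap[Z]\big)\leq C^m\vol(Z).
\]
\end{lemma}

\begin{proof}
Discarding summands, we obtain a generic isomorphism $P\to P'$,
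where $P'$ is a sum of $m$ elementary line bundles.
The class $c_a(P)\cap[Z]$ is the push-forward of the zero locus of a general
section of $P\boxtimes\OO(1)$ on $Z\times\PP^{m-a}$.
Every component of this locus meets the open set where $P\cong P'$.
Hence $(c_a(P')-c_a(P))\cap[Z]$ is effective.
The volume of $c(P')\cap[Z]$ is at most $C^m\vol(Z)$ by (\ref{cut}).
\end{proof}

Note that a globally generated bundle $\mathcal V$ is a subbundle of
a sum of copies of $\det\mathcal V$, since
$\mathcal V^\vee\otimes\det\mathcal V$ is globally generated.

\section{Main Results}\label{results}

On $M_0$ we have the vector bundles
\[
F=\pi_*\big(f^*N(-p_1)\big),\qquad U=\bigoplus_{i=2}^k\ev_i^*N.
\]
The ideal $I$ expresses the condition that $f$ maps into $X$.
Hence the natural map $F^\vee\to I/I^2$ is surjective.
On a component $v$, the summands of $f^*N$ have degree at most
$(r+2)d_v<m_v$.
Working from the leaves of the dual tree to the root, we see that
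\begin{equation}\label{vanish}
H^0\big(f^*N(-p_1-\cdots-p_k)\big)=0
\end{equation}
for every curve in $M_0$.
So $F$ is a subbundle of $U$, and we obtain a surjection
\begin{equation}\label{surj}
U^\vee\to I/I^2.
\end{equation}

\begin{definition}
$\Gamma=c(U)\cap s(M_0,Z_0)\in A_*(M_0)$, where $s$ is the Segre class.
\end{definition}

We shall prove the following two propositions
in sections \ref{PA} and \ref{PB}.

\begin{prop}\label{segre}
The class $\Gamma$ is effective, and $\vol(\Gamma)\leq C^k\vol(Z_0)$.
\end{prop}

\begin{prop}\label{virtual}
There are effective cycles $W_+,W_-$ on $M_0$ such that
\[
d!^q\,[M]^{\rm vir}=\rho_*(W_+-W_-),\qquad
\vol(W_++W_-)\leq C^k\vol(\Gamma).
\]
\end{prop}

Choose any K\"ahler form in the class $H$.
For $\alpha\in H^*(X,\mathbb{C})$, let $\|\alpha\|$ be the infimum of
the supremum norms of the closed forms representing $\alpha$.

\begin{theorem}\label{main}
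For every $n$ there is a constant $C$ with the following property.
Let $X$ be a smooth connected projective variety of dimension $n$,
and let $H$ be a very ample line bundle such that $H-K_X$ is nef.
Then, for all $d,l\geq1$ and $\alpha_1,\ldots,\alpha_l\in H^*(X,\mathbb{C})$,
\[
\sum_{H\cdot\beta=d}
\big|\langle\alpha_1,\ldots,\alpha_l\rangle^X_{0,\beta}\big|
\leq C^{d+l}\,l!\,H^n\,\|\alpha_1\|\cdots\|\alpha_l\|.
\]
\end{theorem}

\begin{proof}
Assume (\ref{hyp}) first.
On $X^l$, the product of forms representing the $\alpha_i$ is,
at each point, a sum of at most $C^l$ decomposable forms,
each bounded by the product of the norms.
By Wirtinger's theorem and (\ref{cut}), an effective cycle $W$ on $M_0$ satisfies
\[
\Big|\int_W\prod_i\ev_i^*\alpha_i\Big|
\leq C^l\prod_i\|\alpha_i\|\int_We^{L_{p_1}+\cdots+L_{p_l}}
\leq C^le^{rl}\prod_i\|\alpha_i\|\cdot\vol(W).
\]
Apply this to the part of $W_\pm$ in each class $\beta$ and add up.
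Propositions \ref{segre}, \ref{virtual} and lemma \ref{initial}
give the assertion, because $k=l+qd$ and $q$ depends only on $n$.

In general, $H'=K_X+(n+2)H$ is very ample and embeds $X$ as an intersection
of quadrics \cite[Theorem 1]{el}. So $H'$ satisfies (\ref{hyp}).
As in section \ref{families}, $H'-H$ is globally generated and $cH-H'$ is nef.
Thus $H'\cdot\beta\leq cd$ and $H'^n\leq c^nH^n$.
Moreover $H'$ contains a K\"ahler form larger than the given one,
and the norms with respect to it are smaller.
Therefore the assertion for $H'$ implies that for $H$.
\end{proof}

Every projective manifold has a line bundle $H$ as in the theorem.
Summing over $d$ and $l$, we obtain the convergence of the genus zero potential.

\begin{cor}\label{conv}
Let $X,H,C$ be as in theorem \ref{main}.
Let $\omega$ be a real $(1,1)$-class such that $\omega-tH$ is nef for some
$t>\log C$, and let $\|\tau\|<1/C$. Then the series
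\[
\sum_{\beta\neq0}\sum_{l\geq0}\frac{1}{l!}
\langle\tau,\ldots,\tau\rangle^X_{0,l,\beta}\,e^{-\omega\cdot\beta}
\]
converges absolutely.
\end{cor}

The terms with $l=0$ are bounded by means of the divisor equation.

\section{Calabi--Yau Threefolds and Gopakumar--Vafa Invariants}\label{cy}

Let $X$ be a CY threefold and let $N_\beta$ be its $0$-pointed genus zero
GW invariant. The genus zero GV invariant is
\[
n^0_\beta=\sum_{a|\beta}\frac{\mu(a)}{a^3}N_{\beta/a},
\]
where $\mu$ is the M\"obius function and classes are taken modulo torsion.

\begin{cor}\label{gv}
There is an absolute constant $C_0$ such that, for every CY threefold $X$,
every ample line bundle $H$ and every $d\geq1$,
\[
\sum_{H\cdot\beta=d}|n^0_\beta|\leq C_0^{\,d}\,H^3 .
\]
\end{cor}

\begin{proof}
By Demailly's theorem \cite{de}, $2K_X+mH$ is very ample for
$m\geq2+\binom{3n+1}{n}$. Hence $122H$ is very ample.
We apply theorem \ref{main} to this line bundle,
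with $l=1$ and $\alpha_1=122H$.
The norm of $\alpha_1$ is bounded by an absolute constant.
The divisor equation gives $\sum_{H\cdot\beta=d}|N_\beta|\leq C^dH^3$,
and the assertion follows.
\end{proof}

Let $\omega$ be a K\"ahler class such that $\omega-tH$ is nef,
and assume $x=C_0e^{-t}<1$. For any $B$-field $B$, put
$Q^\beta=e^{(-\omega+\sqrt{-1}B)\cdot\beta}$.
Corollary \ref{gv} bounds the instanton correction to the Yukawa coupling:
\[
\sum_{\beta\neq0}\Big|n^0_\beta\,(H\cdot\beta)^3\frac{Q^\beta}{1-Q^\beta}\Big|
\leq\frac{H^3}{1-e^{-t}}\sum_{d\geq1}d^3x^d.
\]
The classical term is $H^3$.
So the relative size of the correction, and the relative error made by
truncating it at a given degree, are bounded independently of $X$.

\section{Proof of Proposition \ref{segre}}\label{PA}

\subsection{Outline of Proof}
For a family $Z$, let $\Gamma(Z)$ be the push-forward to $M_0$ of
$c(U)\cap s(Z\times_{Z_0}M_0,Z)$.
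It does not change if $Z$ is replaced by a birational model.
If $Z$ maps into $M_0$, it is the push-forward of $c(U)\cap[Z]$.

\begin{lemma}\label{dominate}
The class $\Gamma(Z)$ is effective.
Assume that $Z$ is smooth and that $I\OO_Z=\OO_Z(-D)$ for a divisor $D$.
Let $R=\sum a_iZ_i$ be a semiample $\mathbb{Q}$-divisor with $R\geq D$.
Then $\sum a_i\Gamma(Z_i)-\Gamma(Z)$ is effective.
\end{lemma}

\begin{proof}
The bundle $U$ is globally generated. This settles the first assertion if
$I\OO_Z=0$. Otherwise we may assume that $Z$ and $D$ are as stated.
By (\ref{surj}), $\OO_D(D)$ is a subbundle of $U|_D$.
The quotient $Q$ is globally generated, and $\Gamma(Z)=c(Q)\cap[D]$.

If $Z_i\not\subset D$, then $\Gamma(Z_i)=c(Q)\cap(D\cdot Z_i)$.
If $Z_i\subset D$, then $\Gamma(Z_i)=c(Q)\cap([Z_i]+D\cdot Z_i)$.
Let $R_D$ be the part of $R$ supported in $D$. We obtain
\[
\sum a_i\Gamma(Z_i)-\Gamma(Z)=c(Q)\cap\big([R_D-D]+c_1(R)\cap[D]\big),
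\]
which is effective.
\end{proof}

We shall apply this lemma repeatedly, starting from the components of $Z_0$,
until all families map into $M_0$.
There are at most $\dim Z_0\leq Ck$ steps.
We have to choose the divisors $R$ so that the volume is multiplied by
at most $C^k$ in total.
They are constructed in subsections \ref{tree} and \ref{vdm}.
In subsections \ref{inh} and \ref{states} we define a modified volume
which is multiplied by at most $C$ at each step.

\subsection{Order of Contact}\label{tree}
A component of a family is {\em inner} if it and all its ancestors are
mapped into $X$.
It is {\em active} if it is not mapped into $X$ but all its proper ancestors are.
A family maps into $M_0$ if and only if it has no active component.

Let $w$ be active. Then $f(p_w)\in X$.
Let $j_w$ be the length at $p_w$ of the preimage of $X$ in $w$.
By lemma \ref{contact},
\begin{equation}\label{jbound}
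1\leq j_w\leq c\,d_w,\qquad\text{hence}\quad m_w>9j_w.
\end{equation}

In this and the next two subsections we fix $w$ and write $p=p_w$, $j=j_w$.
Assume that $Z$ is smooth. Let $Z'\subset Z$ be a prime divisor,
with valuation $\ord$.
Over the generic point of $Z'$, the component $w$ degenerates to a stable curve.
Let $T$ be its dual tree and $v_0$ the vertex carrying $p$.
We give a bounded edge the length $\ord$ of its smoothing parameter,
and we represent each special point of $w$ by a half-line.
All edges are oriented away from the infinite end of the half-line of $p$.

\begin{lemma}\label{potential}
There is a continuous piecewise linear function $V\geq\ord(I)$ on $T$,
with integer slopes, such that $s=-V'$ has the following properties.
\begin{enumerate}
\item $V(v)=0$ if and only if the component $v$ is not mapped into $X$.
If this holds and $V>0$ just before $v$, then the value of $s$ on arrival
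at $v$ is the order of contact of $v$ with $X$ at $p_v$.
\item $s$ is nondecreasing along each edge.
It equals $j$ near the infinite end of the half-line of $p$,
and it is nonpositive on the other half-lines.
\item At a vertex $v$, the sum of the outgoing values of $s$ is at least
the incoming value minus $c\,d_v$.
\end{enumerate}
Moreover, let $g$ be a local equation of $X$ near $f(p)$.
Then the Taylor coefficients of $g\circ f$ at the section $p$ have order
at least $V(v_0)$.
\end{lemma}

\begin{proof}
We work over the local ring of $Z'$.
After a finite extension, the lift of $w$ to $Y$ extends to a semistable
model which dominates the stable one.
We may assume that the horizontal part of the pull-back of $E$ and
the special points are supported on disjoint sections of the smooth locus.
Represent all these sections by half-lines.
Let $V$ at a vertex be the multiplicity of $E$ along the component,
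measured by the extension of $\ord$.
Extend $V$ linearly to the bounded edges. On a half-line, let the slope
toward infinity be the multiplicity of the section in $E$.

Modulo $I$ the curve maps into $X$, so $V\geq\ord(I)$.
Near a node, the local equation of $E$ is a monomial times a unit.
This gives the integrality of the slopes and (1).
The sum of the slopes of $V$ leaving a vertex $v$ is the degree of $E$ on $v$.
By lemma \ref{contact}, it is at most $c\,d_v$.
Components outside the stable model have degree zero.
Adding these inequalities over a branch which hangs off $T$, we see that
the slope of $V$ into such a branch is nonnegative.
The same argument applies to the half-lines of $T$.
Restricting $V$ to $T$, we obtain (2) and (3).
The last assertion holds because $g\circ f$ vanishes to order at least
$V(v_0)$ along $v_0$.
\end{proof}

\subsection{Vandermonde Determinants}\label{vdm}
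Take a coordinate $z$ on $w$ with its pole at $p$.
For two outgoing special points $a,b$, the difference $z_a-z_b$ is
a regular section of $\psi_p$ on $Z$.
Its order along $Z'$ is the length of the common part of the paths
from $v_0$ to $a$ and to $b$.

For a set $S$ of $J$ outgoing special points, $2\leq J\leq m_w$, put
\[
\Delta_S=\prod_{\{a,b\}\subset S}(z_a-z_b)\qquad\text{(up to sign)}.
\]
Let $\phi_S(x)$ be the number of points of $S$ lying beyond $x\in T$. Then
\begin{equation}\label{energy}
\ord(\Delta_S)=\int\binom{\phi_S}{2},
\end{equation}
where the integral is over the bounded edges.
Let $\mathcal E_J$ be the minimum of (\ref{energy}) over the sets with $J$
elements. We call $S$ {\em optimal} if it attains the minimum.
Optimal sets are the non-archimedean version of Fekete points, and
$\mathcal E_J/\binom J2$ is minus the logarithm of the $J$-th diameter.

\begin{definition}
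Replace $Z$ by a smooth birational model on which the base ideal of the
sections $\Delta_S$, $|S|=J$, defines a divisor $B_J$. We set
\[
G_{w,J}=\binom J2\psi_p-B_J.
\]
For $J<2$ or $J>m_w$, we set $G_{w,J}=0$.
\end{definition}

The class $G_{w,J}$ is globally generated,
and $B_J$ has multiplicity $\mathcal E_J$ along $Z'$.
We pass to higher birational models whenever necessary;
this changes no volume.

\begin{lemma}\label{schwarz}
If $2\leq J\leq8j+1$, then
$j\,\mathcal E_J\big/\binom J2\leq V(v_0)-\ord(I)$.
\end{lemma}

\begin{proof}
Averaging over subsets shows that $\mathcal E_J/\binom J2$ is nondecreasing
in $J$. So we may assume $J=8j+1$, which is allowed by (\ref{jbound}).
Let $S$ be optimal, let $a\in S$, and put $S'=S\setminus\{a\}$,
$\phi=\phi_{S'}$.

We construct a path from $v_0$ along which $8s\geq\phi$.
This inequality holds on arrival at $v_0$.
Suppose that it holds on arrival at $v$.
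If $\phi=0$ on some outgoing edge of $v$, we stop.
Otherwise, by lemmas \ref{potential} and \ref{many},
the sum of the integers $8s-\phi$ over the $m_v$ outgoing edges is at least
$-8c\,d_v>-m_v$. So one of them is nonnegative.
On that edge $s>0$. Hence it is a bounded edge,
and we follow it to the next vertex.

When the path stops, choose a special point $a'$ beyond an outgoing edge
with $\phi=0$. Since $S$ is optimal,
\[
\sum_{b\in S'}\ord(z_a-z_b)\leq\sum_{b\in S'}\ord(z_{a'}-z_b)
=\int_{\rm path}\phi\leq8\big(V(v_0)-\ord(I)\big).
\]
Summing over $a$ gives $2\mathcal E_J\leq8J(V(v_0)-\ord(I))$.
This is the assertion, because $J-1=8j$.
\end{proof}

\begin{lemma}\label{divisor}
Let $2\leq J\leq8j$. On a smooth model of $Z$ with $I\OO_Z=\OO_Z(-D)$,
there is a $\mathbb{Q}$-divisor $R\geq D$ in the semiample class
\[
\ev_p^*H'+\frac{j}{\binom J2}\,G_{w,J}.
\]
\end{lemma}

\begin{proof}
The coefficient of order $j$ of the map normal to $X$ is a nonzero section
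of $\ev_p^*N\otimes\psi_p^{j}$.
By (\ref{Hprime}), we can pair it with a section of $N^\vee\otimes H'$
to obtain a nonzero section $\sigma$ of $\ev_p^*H'\otimes\psi_p^j$. Put
\[
R=\operatorname{div}(\sigma)-\frac{j}{\binom J2}B_J.
\]
Along every prime divisor, $\ord(\sigma)\geq V(v_0)$ by lemma \ref{potential}.
Hence $R\geq D$ by lemma \ref{schwarz}.
\end{proof}

\subsection{Restriction to a Divisor}\label{inh}
Let $T_0$ be the set of vertices of $T$ which are inner components of $Z'$.
The vertices of $T$ which are active components of $Z'$ are called {\em exits}.
If $T_0$ is empty, then $v_0$ is the only exit. We set
\[
\mu=\sum_{v\in T_0}m_v,\qquad j'=\sum_{u:\,\text{exit}}j_u.
\]
Lemmas \ref{potential} and \ref{many} give
\begin{equation}\label{conserve}
j'-j+\mu\geq0.
\end{equation}

\begin{lemma}\label{inherit}
Let $2\leq J\leq m_w$. There are integers $J_u\geq0$, indexed by the exits,
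such that $G_{w,J}|_{Z'}-\sum_uG_{u,J_u}$ is effective on a model of $Z'$ and
\begin{equation}\label{error}
\sum_u|J_u-4j_u|\leq|J-4j|+4(j'-j)+3\mu.
\end{equation}
\end{lemma}

\begin{proof}
Take an optimal set $S$, put $\phi=\phi_S$,
and let $J_u$ be the value of $\phi$ on arrival at $u$.

The bundle $G_{w,J}|_{Z'}$ is generated by the leading coefficients of the
determinants of the optimal sets.
For each exit $u$ with $2\leq J_u\leq m_u$, choose one special point of $w$
beyond each outgoing edge of $u$.
Replace the points of $S$ beyond $u$ by any $J_u$ of the chosen points.
By (\ref{energy}), the new set is again optimal.
As these choices vary, the leading coefficient is a fixed factor times
the product of the corresponding Vandermonde determinants on the exits.
So we have found a linear subsystem whose moving part is $\sum G_{u,J_u}$.

To prove (\ref{error}), consider the subtree formed by the half-line of $p$,
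the vertices of $T_0$, the bounded edges leaving them, and the exits.
Regard $\phi-4s$ as an integer flow on it.
Its sources and sinks, other than the exits, are as follows.
The amount $J-4j$ enters at infinity.
The flow $\phi$ loses at most $m_v$ at a vertex $v\in T_0$.
The flow $4s$ loses at most $4c\,d_v\leq m_v$ at such a vertex,
and it loses nothing elsewhere.
Hence its total gain is at most $4(j'-j)+\mu$.
So the total strength of these sources and sinks is at most
the right hand side of (\ref{error}).

Decompose the flow into unit paths, each running from a source to a sink
in the direction of the flow.
The exit $u$ is an end of exactly $|J_u-4j_u|$ paths.
It is therefore enough to show that no path joins two exits.

Suppose that a path runs from an exit $u_1$ to an exit $u_2$.
Let $v$ be their last common ancestor, and $P_i$ the segment from $v$ to $u_i$.
Then $\phi\leq4s-1$ on $P_1$ and $\phi\geq4s+1$ on $P_2$.
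In particular $J_{u_2}\geq1$ and $J_{u_1}<4j_{u_1}<m_{u_1}$.
Remove from $S$ a point beyond $u_2$, and add a point beyond an outgoing
edge of $u_1$ on which $\phi=0$.
The change of (\ref{energy}) is at most
\[
\int_{P_1}\phi-\int_{P_2}(\phi-1)<4\int_{P_1}s-4\int_{P_2}s=4V(v)-4V(v)=0.
\]
This contradicts the optimality of $S$.
\end{proof}

\subsection{Modified Volume}\label{states}
\begin{definition}
A {\em state} is a family $Z$ together with an integer $J_w\geq0$ and
a rational number $\theta_w\in[0,1]$ for each active component $w$.
It is {\em balanced} if $2j_w\leq J_w\leq8j_w$ and $\theta_w\geq\frac12$
for all $w$.
\end{definition}

To a state we associate the admissible class
\[
\Theta=\Theta_0+\sum_{w:\,\text{active}}\theta_wG_{w,J_w}
\]
and the numbers
\[
\delta=\sum_{w:\,\text{active}}\big(|J_w-4j_w|+(1-\theta_w)j_w\big),\qquad
\eta=5\sum_{w:\,\text{active}}j_w+4\sum_{v:\,\text{inner}}m_v.
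\]
Its {\em modified volume} is
\[
\Psi=e^{C_1(\delta-\eta)}\vol(Z,\Theta).
\]
The constant $C_1$ depends only on $n$ and is fixed by the next lemma.

\begin{lemma}\label{reset}
If $C_1$ is large enough, then every state can be replaced by a balanced
state on the same family without increasing $\Psi$.
\end{lemma}

\begin{proof}
If the conditions fail at $w$, replace $(J_w,\theta_w)$ by $(4j_w,1)$.
This decreases $\delta$ by at least $j_w/2$.
The class $8j_w^2\psi_{p_w}-G_{w,4j_w}$ is effective.
By (\ref{sqrt}), the new volume is at most
\[
\vol(Z,\Theta+8j_w^2\psi_{p_w})\leq e^{Cj_w}\vol(Z,\Theta).
\]
So it suffices to take $C_1\geq2C$.
\end{proof}

\begin{lemma}\label{step}
Consider a balanced state on a family $Z$ which does not map into $M_0$.
Then there are a divisor $R=\sum a_iZ_i$ as in lemma \ref{dominate},
on a model of $Z$, and states on the $Z_i$, such that
$\sum a_i\Psi_i\leq C\Psi$.
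\end{lemma}

\begin{proof}
Choose an active component $w$, and write $j=j_w$, $J=J_w$, $G=G_{w,J}$.
Take $R$ from lemma \ref{divisor}.
Decrease $\theta_w$ by $1/(4j)$.
This increases $\delta$ by $\frac14$ and replaces $\Theta$ by the admissible
class $\Theta'=\Theta-G/(4j)$.
Since $G$ and $\Theta'$ are nef, we have
$\int_ZG\,e^{\Theta'}\leq4j\vol(Z,\Theta)$.
Also $\binom J2\geq j^2$. Together with (\ref{cut}), this gives
\begin{equation}\label{cost}
\sum a_i\vol(Z_i,\Theta')=\int_ZR\,e^{\Theta'}\leq(cr+4)\vol(Z,\Theta).
\end{equation}

We define a state on $Z_i$.
Apply lemma \ref{inherit} to every active component of $Z$.
An exit $u$ receives the integer $J_u$ of that lemma,
and the current value of $\theta$ of the component from which it arises.
Any other active component of $Z_i$ receives $(J,\theta)=(0,1)$.
By lemma \ref{inherit}, the class $\Theta_i$ of this state satisfies
$\vol(Z_i,\Theta_i)\leq\vol(Z_i,\Theta')$.

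For each active component of $Z$, in the notation of subsection \ref{inh},
(\ref{conserve}) gives
\[
(1-\theta)j'\leq(1-\theta)j+(j'-j+\mu).
\]
Adding (\ref{error}), we see that replacing this component by its exits
increases $\delta$ by at most $5(j'-j)+4\mu$.
This is its contribution to the increase of $\eta$.
Any other active component $u$ of $Z_i$ adds $4j_u$ to $\delta$ and
$5j_u$ to $\eta$.
Finally, inner components degenerate to inner components,
and this does not decrease $\eta$. Hence
\[
\delta_i-\eta_i\leq\delta-\eta+\tfrac14.
\]
Now the assertion follows from (\ref{cost}).
\end{proof}

\subsection{End of Proof}
Start with the irreducible components of $Z_0$.
Their generic curves are irreducible and active, and we give them
$(J,\theta)=(0,1)$.
Then $\delta-\eta=-j$, so the total modified volume is at most $\vol(Z_0)$.

Apply lemmas \ref{reset} and \ref{step} alternately to every family which
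does not map into $M_0$. The dimension drops at each step.
(In dimension zero, $R=0$ and the family disappears.)
After at most $\dim Z_0\leq Ck$ steps we are left with families $Z_i$ mapping
into $M_0$ and coefficients $a_i>0$ such that
$\sum a_i\Psi_i\leq C^k\vol(Z_0)$.
For these families $\Theta=\Theta_0$ and $\delta=0$.
Also $\eta\leq8k$, because a stable tree with $k$ legs has fewer than $k$ edges.
Therefore
\[
\sum a_i\vol(Z_i)\leq C^k\vol(Z_0).
\]
By lemma \ref{dominate}, the class $\Gamma$ is effective and
\[
\vol(\Gamma)\leq\sum a_i\vol\big(c(U)\cap[Z_i]\big).
\]
The bundle $U$ satisfies the assumptions of lemma \ref{chern}
and has rank at most $rk$.
This proves proposition \ref{segre}.

\section{Proof of Proposition \ref{virtual}}\label{PB}

Siebert's formula \cite{si} states that the virtual class is the part of
$c(T^{\rm vir})^{-1}c(T_A)\cap s(M,A)$ of the virtual dimension.
In our situation $T_A-T^{\rm vir}=\pi_*(f^*N(-p_1))$,
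and the pull-back of this bundle to $M_0$ is $F$.
Moreover $\rho_*s(M_0,Z_0)=d!^q\,s(M,A)$. Hence
\begin{equation}\label{siebert}
d!^q\,[M]^{\rm vir}=\rho_*\big\{c(U/F)^{-1}\cap\Gamma\big\},
\end{equation}
where the braces select the virtual dimension in each class $\beta$.

We rewrite $c(U/F)^{-1}$. By Serre duality,
\[
(U/F)^\vee=\Big(R^1\pi_*f^*N\big(-\textstyle\sum p_i\big)\Big)^\vee
=\pi_*(\wl\otimes f^*N^\vee).
\]
The bundle $N$ has rank $r-n$, so it is generated by $r$ general sections.
Dualizing, we obtain an exact sequence
\[
0\to N^\vee\to\OO_X^{\,r}\to\mathcal V\to0,
\]
where $\mathcal V$ is globally generated of rank $n$ and
$\det\mathcal V=\det N$.
By (\ref{vanish}), $R^1\pi_*(\wl\otimes f^*N^\vee)=0$.
So we have an exact sequence of vector bundles
\[
0\to(U/F)^\vee\to(\pi_*\wl)^{\oplus r}\to P\to0,\qquad
P=\pi_*(\wl\otimes f^*\mathcal V).
\]
Residues trivialize $\pi_*\wl$.
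Hence $P$ is globally generated of rank at most $rk$, and
$c(U/F)^{-1}=c(P^\vee)$.

Next we check that lemma \ref{chern} applies to $P$ on any subvariety
$Z\subset M_0$.
It is enough to embed $\pi_*(\wl\otimes f^*\det N)$ generically in
a sum of elementary line bundles.
On a component $v$, the line bundle $\wl\otimes f^*\det N$ has degree at most
\[
m_v-1+(r+2)d_v<2(m_v+1).
\]
So a section $\xi$ which vanishes to second order at all special points is zero.
The value of $\xi$ at a special point $z$ lies in $\ev_z^*\det N$.
Choose a global section $\xi_0$ of $\wl\otimes f^*\det N$ whose value at $z$
is not identically zero on $Z$.
Then $(\xi_0\,d\xi-\xi\,d\xi_0)(z)$ lies in $\ev_z^*(\det N)^2\otimes\psi_z$.
These maps give the required embedding.

Let $W_+$ and $W_-$ be effective cycles representing
$\{\sum_{a\text{ even}}c_a(P)\cap\Gamma\}$ and
$\{\sum_{a\text{ odd}}c_a(P)\cap\Gamma\}$.
Then (\ref{siebert}) is the first formula of the proposition.
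Lemma \ref{chern}, applied to the components of an effective cycle
representing $\Gamma$, gives the second.
This proves proposition \ref{virtual}.

\appendix

\section{Proof of Lemma \ref{contact}}\label{appA}

By (\ref{Hprime}), $cH-E$ is nef on $E$.
Since $c\geq4$, it remains to prove the following statement.
If $f:\PP^1\to\PP^r$ has degree $d\geq1$ and its image is not contained in $X$,
then $f^{-1}(X)$ has length at most $4d$.
We let the curve deform together with the embedding,
as in the method of Clemens and Ein \cite{ein}.

Let $B\subset H^0(X,H)^{r+1}$ be the open set of tuples $b$ which define an
embedding, with image $X_b$.
For fixed $d$ and $e$, consider the triples $(b,f,\Delta)$ such that
$f(\PP^1)\not\subset X_b$ and $\Delta\subset f^{-1}(X_b)$ is a divisor of
degree $e$. They form a scheme of finite type.
It suffices to show that this scheme does not dominate $B$ when $e>4d$.
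Suppose that it does.
By generic smoothness, there is a triple at which every tangent vector
$\dot b$ of $B$ lifts to a first order deformation of the triple.

Let $g:\Delta\to X$ be the map induced by $f$.
If $\Phi$ is a system of local equations of $X_b$ and $h$ is a local equation
of $\Delta$, then $\Phi\circ f=hu$ for a vector of functions $u$.
These vectors generate a subsheaf of $g^*N$. Let $Q$ be the quotient.
Its length is at least $(r-n-1)e=\frac34(r+1)e$.
The Euler sequence gives a surjection $\OO(d)^{r+1}\to Q$.
Differentiating $\Phi\circ f=hu$ and the identity $\Phi\circ b=0$ on $X$,
we obtain
\[
d\Phi\,(\dot f-g^*\dot b)\equiv\dot h\,u\pmod h.
\]
So for every $\dot b$ there is $\dot f\in H^0(\OO(d))^{r+1}$ having the same
image in $Q$ as $g^*\dot b$.

The kernel $\mathcal K$ of $\OO(d)^{r+1}\to Q$ has slope at most $d-\frac34e$.
So it has a quotient $\OO(a)$ with $a\leq d-\frac34e$.
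The quotient map extends to a nonzero map
\[
\vartheta=(\vartheta_0,\ldots,\vartheta_r):\OO(d)^{r+1}\to\OO(a)(\Delta),
\]
whose restriction to $\Delta$ factors through $Q$.
Choose $i$ with $\vartheta_i\neq0$.
For $x\in H^0(X,H)$, let $\dot b$ have $x$ in the $i$-th place and zero
elsewhere, and put $y_x=\vartheta(\dot f)$.
This is a section of a line bundle of degree $a+e<e/2$, and
\[
y_x|_\Delta=\vartheta_i\cdot g^*x.
\]
The last condition determines $y_x$. Hence $y_x$ is linear in $x$,
and $y_{b_m}=\vartheta_if_m$ for the coordinates $f_m$ of $f$.
Every quadratic relation among the sections $x$ holds among the $y_x$,
because it holds on $\Delta$ and $2(a+e)<e$.
By (\ref{hyp}), the $y_x$ define a map $\PP^1\to X$,
and its composite with the embedding $b$ is $f$.
This is a contradiction.

\section{Proof of Lemma \ref{small}}\label{appB}

\subsection{A Sublemma}
Let $\Sigma$ be a sphere with at least three punctures, with its hyperbolic
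metric, and let $z$ be a puncture.
Uniformize $\Sigma$ so that $z$ is the cusp $\infty$, of width one.
Let $\mathsf E=\sum_\gamma(\operatorname{Im}\gamma\tau)^2$ be the Eisenstein
series of this cusp.
The Weil--Petersson and Takhtajan--Zograf forms on harmonic Beltrami
differentials $\mu$ are
\[
\int_\Sigma|\mu|^2dA\qquad\text{and}\qquad\int_\Sigma\mathsf E\,|\mu|^2dA.
\]
Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of the second
with respect to the first.

\begin{lemma}\label{eigen}
$\lambda_i\leq C/i^2$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $u>0$. The points having a lift with imaginary part larger than $\sqrt u$
form a set of area at most $1/\sqrt u$.
By unfolding, the sum of the terms of $\mathsf E$ with
$\operatorname{Im}\gamma\tau\leq\sqrt u$ has integral $\sqrt u$. Hence
\begin{equation}\label{area}
\operatorname{area}\{\mathsf E>u\}\leq2/\sqrt u.
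\end{equation}
Moreover $\mathsf E$ is subharmonic, it is bounded in the cusps other than $z$,
and $|\nabla\log\mathsf E|\leq2$.

Fix a small absolute constant $\epsilon$. We cover $\Sigma$ by {\em cells}
of two kinds.
The first are the balls of radius $\epsilon/10$ about a maximal
$\epsilon/10$-separated subset of the $\epsilon$-thick part.
For such a cell $b$, let $b^+$ be the ball of twice the radius.
The second are the components $b$ of the $\epsilon$-thin part.
In the flat coordinate $\zeta\in\mathbb{C}/2\pi\sqrt{-1}\,\mathbb{Z}$,
let $b^+$ be obtained by extending $b$ by length $2$ at each boundary circle.
By the collar lemma, the sets $b^+$ have bounded overlap.

Let $\mathsf E_b$ be the supremum of $\mathsf E$ on $b$,
except that we put $\mathsf E_b=1$ for the cusp of $z$.
By the maximum principle and the gradient bound, every other cell contains
in its closure a thick point at which $\mathsf E\geq\mathsf E_b/C$.
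So (\ref{area}) gives
\begin{equation}\label{count}
\mathsf E_b\leq C,\qquad\#\{b:\mathsf E_b>u\}\leq C/\sqrt u.
\end{equation}
In the cusp of $z$, the maximum principle applied to
$\mathsf E-(\operatorname{Im}\tau)^2$ gives
$\mathsf E\leq C(\operatorname{Im}\tau)^2$.

Expand the quadratic differential of $\mu$ on $b^+$ in a Taylor or
Laurent series.
If the coefficients of index $\nu$ with $|\nu|<m$ vanish, where $m\geq0$, then
\begin{equation}\label{decay}
\int_b\mathsf E\,|\mu|^2dA\leq C\,\mathsf E_b\,2^{-m}\int_{b^+}|\mu|^2dA.
\end{equation}
Indeed, the terms of the series are orthogonal for weights which are invariant
under rotation, so it suffices to consider one term.
For a ball this is immediate.
On a thin cell the metric is $|d\zeta|/h(x)$, $x=\operatorname{Re}\zeta$,
where $|h'|\leq1$, and $h$ is comparable to $1/\epsilon$ on $b^+\setminus b$.
The term of index $\nu$ has density $e^{2\nu x}h^2$.
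In the cusp of $z$, there is an additional factor at most $Ch^2$ on the
left hand side, and only the decaying terms occur.
The exponential factor gives (\ref{decay}).

Given $i$, impose these conditions with
$m=\lceil\log_2(i^2\mathsf E_b)\rceil$ on each cell with $\mathsf E_b>i^{-2}$.
By (\ref{count}), their number is at most
$C\sum_{a\geq0}2^{-a/2}\,i\leq Ci$.
On the resulting subspace, the ratio of the two forms is at most $C/i^2$.
Taking $m=0$ on all cells gives $\lambda_1\leq C$.
The lemma follows from the min-max principle.
\end{proof}

\subsection{Proof of Lemma \ref{small}}
We use the following known facts.
On $\Mbar_{0,m}$, the line bundles $\kappa=\pi_*(\wl^2)$ and $\psi_z$ carry
continuous metrics which are smooth in the interior.
Their curvature forms there are absolute positive multiples of
the Weil--Petersson and Takhtajan--Zograf forms \cite{w1,tz,w2,fr}.
Products of positive currents with continuous potentials have no mass on
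proper analytic subsets.
So intersection numbers on a variety whose image meets the interior are
computed by integrating these forms.

We may assume that $Z$ is smooth. Let $v$ be the component containing $z$.
The family $Z$ maps to $\Mbar_{0,m_v+1}$, and its generic point goes to
the interior.
The difference of $\Theta$ and the pull-back of $\kappa$ is nef.
After adding an arbitrarily small ample class, we represent this difference
by a K\"ahler form.
Then $\Theta$ is represented by a form $\Omega$ which dominates the
curvature of $\kappa$.
By lemma \ref{eigen} and the min-max principle, we have pointwise
\[
(\Omega+t\psi_z)^{\dim Z}\leq\prod_{i\geq1}\Big(1+\frac{Ct}{i^2}\Big)\,
\Omega^{\dim Z}\leq e^{\pi\sqrt{Ct}}\,\Omega^{\dim Z}.
\]
This proves (\ref{sqrt}). The case $t=1$ gives the first inequality of (\ref{cut}).

On the closure of $v$, the bundle $\wl(-z)$ is generated by the forms with
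simple poles at two special points other than $z$.
Hence $\pi_*(\wl(-z)\cdot L)$ is nef, and so is $\Theta-L_z$.
Since $L_z^{r+1}=0$, a termwise comparison gives
\[
\int_ZL_z\,e^{L_z}e^{\Theta-L_z}\leq r\int_Ze^{L_z}e^{\Theta-L_z}.
\]
This is the second inequality of (\ref{cut}).

\section{Proof of Lemma \ref{initial}}\label{appC}

We use Zinger's bound for projective space \cite[Theorem 1]{z1}:
\begin{equation}\label{zinger}
\big|\langle b_1!\,\tau_{b_1}H^{c_1},\ldots,b_a!\,\tau_{b_a}H^{c_a}
\rangle^{\PP^r}_{0,d}\big|\leq a!\,C^{a+d}.
\end{equation}
In this appendix $\psi_i$ is the cotangent line class on a space of stable maps,
and $L_i=\ev_i^*H$.

The class $\psi_i+2L_i$ is nef.
To see this, take a family over a curve and consider the component carrying $p_i$.
If its degree $d'$ is zero, it is a stable curve, so $\psi_i\geq0$.
Otherwise the Hodge index theorem gives $(L-d'p_i)^2\leq0$,
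that is, $d'^2\psi_i+2d'L_i\geq L^2\geq0$.

Extend $\Theta_0$ to a nef class on $\Mbar_{0,k}(\PP^r,d)$ by using the
pull-back of $\wl$ from the stabilized curve. Put $m=\dim Z_0\leq Ck$.
The class of $X$ in $\PP^r$ is $H^n$ times that of a linear space.
The scheme $Z_0$ consists of components of the expected dimension of the locus
where $p_1$ lies on $X$ and the last $qd$ points lie on their hyperplanes. Hence
\[
m!\,\vol(Z_0)\leq H^n\int_{\Mbar_{0,k}(\PP^r,d)}
\Theta_0^m\,L_1^{r-n}\prod_{i=l+1}^kL_i.
\]
Write the right hand side as an integral over the $m$-th fiber power of
the universal curve, and pull it back to $\Mbar_{0,k+m}(\PP^r,d)$.
On the factor of index $i>k$, the class $\psi_i$ exceeds the pull-back of $\wl$
by an effective boundary divisor. So the integral is at most
\[
\int_{\Mbar_{0,k+m}(\PP^r,d)}L_1^{r-n}\prod_{i=l+1}^kL_i
\prod_{i=k+1}^{k+m}(\psi_i+3L_i)^2.
\]
By (\ref{zinger}), this is at most $C^k(k+m)!$.
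Finally $(k+m)!\leq2^{k+m}k!\,m!$ and $k!\leq(q+1)^k\,l!\,d!^q$.
This proves lemma \ref{initial}.

\begin{thebibliography}{99}
\bibitem{ci} T. Coates and H. Iritani,
On the convergence of Gromov--Witten potentials and Givental's formula,
{\it Michigan Math. J.} {\bf 64} (2015), 587--631.
\bibitem{de} J.-P. Demailly,
Effective bounds for very ample line bundles,
{\it Invent. Math.} {\bf 124} (1996), 243--261.
\bibitem{dk} M. Demirtas, M. Kim, L. McAllister, J. Moritz and A. Rios-Tascon,
Small cosmological constants in string theory, arXiv:2107.09064.
\bibitem{diw} A. Doan, E.-N. Ionel and T. Walpuski,
The Gopakumar--Vafa finiteness conjecture, arXiv:2103.08221.
\bibitem{ein} L. Ein,
Subvarieties of generic complete intersections,
{\it Invent. Math.} {\bf 94} (1988), 163--169.
\bibitem{el} L. Ein and R. Lazarsfeld,
Syzygies and Koszul cohomology of smooth projective varieties of arbitrary
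dimension, {\it Invent. Math.} {\bf 111} (1993), 51--67.
\bibitem{fr} G. Freixas i Montplet,
An arithmetic Riemann--Roch theorem for pointed stable curves,
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 335--369.
\bibitem{fulton} W. Fulton,
{\it Intersection Theory}, second edition, Springer, 1998.
\bibitem{ga} A. Gathmann,
Absolute and relative Gromov--Witten invariants of very ample hypersurfaces,
{\it Duke Math. J.} {\bf 115} (2002), 171--203.
\bibitem{gv} R. Gopakumar and C. Vafa,
M-theory and topological strings II, hep-th/9812127.
\bibitem{ip} E.-N. Ionel and T. Parker,
The Gopakumar--Vafa formula for symplectic manifolds,
{\it Ann. of Math.} {\bf 187} (2018), 1--64.
\bibitem{ir1} H. Iritani,
Convergence of quantum cohomology by quantum Lefschetz, math/0506236.
\bibitem{ir2} H. Iritani,
Convergence of Gromov--Witten potentials by localization, arXiv:2611.41362.
\bibitem{konishi} Y. Konishi,
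Integrality of Gopakumar--Vafa invariants of toric Calabi--Yau threefolds,
{\it Publ. Res. Inst. Math. Sci.} {\bf 42} (2006), 605--648.
\bibitem{llyz} C. Li, Z. Liu, T. Y. Yu and C. Zhang,
Convergence and semisimplicity of big quantum cohomology of flag varieties,
arXiv:2610.28418.
\bibitem{mc} M. McLean,
Bounds for genus zero Gromov--Witten invariants, arXiv:2606.16997.
\bibitem{mi} T. Milanov,
Convergence of the big $J$-function of a GKM manifold, arXiv:2611.23650.
\bibitem{peng} P. Peng,
A simple proof of Gopakumar--Vafa conjecture for local toric Calabi--Yau
manifolds, {\it Comm. Math. Phys.} {\bf 276} (2007), 551--569.
\bibitem{si} B. Siebert,
Virtual fundamental classes, global normal cones and Fulton's canonical classes,
in {\it Frobenius Manifolds}, Vieweg, 2004, 341--358.
\bibitem{sv} J. St\"uckrad and W. Vogel,
An algebraic approach to the intersection theory,
{\it Queen's Papers in Pure and Appl. Math.} {\bf 61} (1982), 1--32.
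\bibitem{tz} L. Takhtajan and P. Zograf,
A local index theorem for families of $\bar\partial$-operators on punctured
Riemann surfaces and a new K\"ahler metric on their moduli spaces,
{\it Comm. Math. Phys.} {\bf 137} (1991), 399--426.
\bibitem{w1} S. Wolpert,
On obtaining a positive line bundle from the Weil--Petersson class,
{\it Amer. J. Math.} {\bf 107} (1985), 1485--1507.
\bibitem{w2} S. Wolpert,
Cusps and the family hyperbolic metric,
{\it Duke Math. J.} {\bf 138} (2007), 423--443.
\bibitem{z1} A. Zinger,
The genus 0 Gromov--Witten invariants of projective complete intersections,
{\it Geom. Topol.} {\bf 18} (2014), 1035--1114.
\bibitem{z2} A. Zinger,
Some conjectures on the asymptotic behavior of Gromov--Witten invariants,
arXiv:1610.02971.
\end{thebibliography}

\end{document}
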